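# The noncommutative residue for Hörmander vector fields with singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** The noncommutative residue is known on Heisenberg manifolds and, more generally, on filtered manifolds. In both cases the filtration has constant rank. We construct it without that assumption, for all real-analytic and for generic smooth systems of weighted Hörmander vector fields. The zeta function of every pseudodifferential operator is meromorphic, with poles of order at most $\dim M+1$, and the top Laurent coefficient is a canonical trace. We prove Birman–Solomyak asymptotics and a Connes trace formula in this setting. The trace is unique on every connected filtered manifold of dimension at least two, but need not be unique when there are singularities.

## 1. Introduction

### Known results

Ponge [Po] constructed the noncommutative residue on a closed Heisenberg manifold. He proved that it is the unique trace on operators of integer order when the manifold is connected, and that it computes the Dixmier trace.

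Dave and Haller [DH] extended the construction to the calculus of van Erp and Yuncken [vEY] on filtered manifolds. Couchet and Yuncken [CY] gave a groupoid description of this residue, and McDonald [McD] proved the Dixmier trace formula for it. Eigenvalue asymptotics of Birman–Solomyak type on filtered manifolds are posed as an open problem in [McD, §2.5]; see [LMSZ] for results on nilpotent groups. All these works assume *equiregularity*: the filtration is by subbundles. This excludes even the Grushin and Martinet structures.

Without equiregularity, Androulidakis, Mohsen and Yuncken [AMY] constructed a pseudodifferential calculus. They also announce work of Mohsen on the leading term of the heat kernel. Colin de Verdière, Hillairet and Trélat [CHT, Theorems II.1, II.2] obtained complete expansions of $\operatorname{Tr}(fe^{t\triangle})$, for a function $f$ and a sub-Laplacian $\triangle$. They assume that the structure is real-analytic, or stratified and nilpotentizable. To my knowledge, no residue trace has been constructed on the general singular calculus.

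### Setting

Let $M$ be a closed $n$-manifold with a smooth positive density $dx$. Let $X_1,\dots,X_p$ be real vector fields with positive integer weights $w_j$. Let $\mathcal F^j$ be the $C^\infty(M)$-module spanned by their iterated brackets of total weight at most $j$. We assume Hörmander's condition: for some $r\ge\max w_j$, the module $\mathcal F^r$ contains all vector fields.

The system is *equiregular* if every $\dim\mathcal F^j(x)$ is constant. Equiregular systems describe exactly the filtered manifolds.

Let $\mathfrak g$ be the free Lie algebra on generators $e_j$ of weights $w_j$, modulo the terms of weight greater than $r$. Extend the generators to a basis $e_1,\dots,e_N$ of brackets, with weights $w_i$, and declare it orthonormal. Let $X_i$ be the corresponding vector fields. For $I=(i_1<\dots<i_n)$ put
$$\lambda_I=\det(X_{i_1},\dots,X_{i_n}),\qquad w(I)=\sum_{i\in I}w_i,$$
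where the determinant is taken with respect to $dx$ and a local orientation. Set
$$\mathcal I_j=(\lambda_I:w(I)\le j),\qquad V(x,\varepsilon)=\Big(\sum_I\varepsilon^{2w(I)}\lambda_I(x)^2\Big)^{1/2},\qquad v(\varepsilon)=\int_M\frac{dx}{V(x,\varepsilon)}.$$
The ideals $\mathcal I_j$ depend only on the modules $\mathcal F^i$. We have $\mathcal I_{nr}=(1)$ and $\varepsilon^{nr}\lesssim V\lesssim\varepsilon^n$ for $0<\varepsilon\le1$.

**Definition.** The system is *tame* if every point of $M$ has a neighbourhood $U$ and a proper smooth map $\pi:W\to U$ from an $n$-manifold such that:

* $\pi$ restricts to a diffeomorphism between open sets of full measure;
* $W$ is covered by smooth charts in which each $\pi^*\mathcal I_j$ is generated by finitely many real-analytic functions, and $\det d\pi$ is an analytic function times a nowhere vanishing smooth function.

**Theorem 1.** *Equiregular systems are tame. So are systems whose modules $\mathcal F^j$ have finitely many analytic generators in suitable local charts. For fixed $p$, weights and $r$, the tame systems contain a residual subset of the $C^\infty$-open set of all Hörmander systems.*

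### The main results

Let $\Psi^m$, $m\in\mathbb C$, be the pseudodifferential operators of order $m$ associated with the system, as defined in §2. Put $\Psi^{\mathbb Z}=\bigcup_{m\in\mathbb Z}\Psi^m$. For equiregular systems this is the calculus of [vEY] (see §7), which includes Ponge's case.

Fix a common multiple $\nu$ of $w_1,\dots,w_p$. Using the Friedrichs extension, put
$$L=1+\sum_{j\le p}(X_j^{\nu/w_j})^*X_j^{\nu/w_j},\qquad\Lambda=L^{1/2\nu}.$$

**Theorem 2 (the residue).** *Suppose the system is tame. There is an integer $q\geq1$ with the following properties.*

1. *For $P\in\Psi^m$, the function $\zeta_P(z)=\operatorname{Tr}(P\Lambda^{-z})$ extends meromorphically to $\mathbb C$. Its poles lie in $m+q^{-1}\mathbb Z$ and have order at most $n+1$.*

2. *Let $\kappa(m)\ge0$ be the largest order of a pole at $0$ among the $\zeta_P$ with $P\in\Psi^m$. Put*
$$\operatorname{Res}_mP=\lim_{z\to0}z^{\kappa(m)}\zeta_P(z).$$
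*For every holomorphic family $P(z)$ of order $m-z$, the trace continues meromorphically and $z^{\kappa(m)}\operatorname{Tr}P(z)\to\operatorname{Res}_mP(0)$. Thus $\operatorname{Res}_m$ does not depend on the regularization. Moreover, $\operatorname{Res}_m(AB)=\operatorname{Res}_m(BA)$ whenever the orders of $A$ and $B$ sum to $m$.*

3. *For large integers $m$, $\kappa(m)$ has a constant value $\kappa\ge1$. The functional $\operatorname{Res}P=\lim_{z\to0}z^\kappa\zeta_P(z)$ is a nonzero trace on $\Psi^{\mathbb Z}$ that vanishes on smoothing operators.*

For $m\notin q^{-1}\mathbb Z$ we have $\kappa(m)=0$, and $\operatorname{Res}_m$ is the analogue of the Kontsevich–Vishik canonical trace.

For a tame system we shall see that
$$v(\varepsilon)\sim c\,\varepsilon^{-d}|\log\varepsilon|^\ell,\qquad c>0,\quad d\in\mathbb Q,\quad d\ge n,\quad \ell\in\{0,\dots,n\}.\tag{1.1}$$

**Theorem 3 (spectral asymptotics).** *Suppose the system is tame. Let $n_\pm(t;T)$ count the eigenvalues of $\pm T$ that exceed $t$.*

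1. *For $m>0$ and every self-adjoint $T\in\Psi^{-m}$, the limits*
$$c_\pm(T)=\lim_{\varepsilon\to0}\ \varepsilon^d|\log\varepsilon|^{-\ell}\,n_\pm(\varepsilon^m;T)$$
*exist and are finite. Also $c_+(\Lambda^{-1})>0$.*

2. *We have $\kappa(-d)=\ell+1$. For self-adjoint $T\in\Psi^{-d}$,*
$$c_+(T)-c_-(T)=\frac{\operatorname{Res}_{-d}T}{\ell!\,d}.$$
*Every $T\in\Psi^{-d}$ has singular values $O(j^{-1}\log^\ell j)$. For every Dixmier trace normalized by $\log^{\ell+1}j$,*
$$\operatorname{Tr}_\omega T=\frac{\operatorname{Res}_{-d}T}{(\ell+1)!\,d^{\ell+1}}.$$

On a filtered manifold, $\ell=0$ and $d$ is the homogeneous dimension. Theorem 3 then gives the leading asymptotics asked for in [McD, §2.5]. It does not give the power-saving remainder conjectured there.

**Theorem 4 (uniqueness).** *Let $M$ be a connected closed filtered manifold with $n\ge2$. Every $P\in\Psi^{\mathbb Z}$ with $\operatorname{Res}P=0$ is a sum of $2n+1$ commutators. Hence every trace is a multiple of $\operatorname{Res}$. In contrast, analytic Hörmander systems on $\mathbb T^2$ can have arbitrarily many linearly independent traces.*

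Section 8 shows that the bound $n+1$ is attained, and that Theorem 2(1) fails for some smooth systems. We treat scalar operators. Existence and uniqueness of traces pass to vector bundles by Morita equivalence.

**Method.** The main step is an exact formula for the diagonal of a kernel (Lemma 3.1). It confines the singularities to the ideal $(\varepsilon^{w(I)}\lambda_I)$, which we then resolve, following Atiyah's treatment of complex powers [At]. Lifting to $\mathfrak g$ is due to Rothschild and Stein [RS]. The description of operators by dilations comes from [DS, vEY, AMY], and its use for traces from [CY, Mo, McD]. That a top Laurent coefficient should be a trace is an idea of Connes and Moscovici [CM].

## 2. The calculus

We follow [vEY, AMY], but work in one global chart and prove what we use.

Write $X_u=\sum u_iX_i$, $\Phi(x,u)=\exp(X_u)x$ and $\delta_su=(s^{w_i}u_i)_i$. Let $u*v$ be the Baker–Campbell–Hausdorff product on $\mathfrak g$, and let $Y_i$ be the left-invariant vector field of $e_i$.

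We use Taylor's formula in the following form. If a smooth compactly supported function satisfies $f(x,\delta_\varepsilon u)=O(\varepsilon^k)$, then $\varepsilon^{-k}f(x,\delta_\varepsilon u)$ is smooth for $\varepsilon\in[0,1]$, and all its derivatives have polynomial growth in $u$.

**Lemma 2.1.** *For small $u,v$ there is a smooth $\mathfrak g$-valued function $b(x,u,v)$, vanishing when $u=0$ or $v=0$, such that*
$$\Phi(\Phi(x,u),v)=\Phi(x,u*v+b(x,u,v)),\qquad b(x,\delta_\varepsilon u,\delta_\varepsilon v)=O(\varepsilon^{r+1}).$$

*Proof.* The linear map $u\mapsto X_u(x)$ is onto. The implicit function theorem gives a unique small solution $b$ orthogonal to its kernel, and
$$|b|\lesssim\operatorname{dist}\big(\Phi(\Phi(x,u),v),\Phi(x,u*v)\big).$$
The values of a smooth function $f$ at these two points have Taylor series $e^{X_u}e^{X_v}f(x)$ and $e^{X_{u*v}}f(x)$. By the Baker–Campbell–Hausdorff formula, these agree up to weighted degree $r$. ∎

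Consequently
$$\mu_\varepsilon(x,u,v)=u*v+\delta_\varepsilon^{-1}b(x,\delta_\varepsilon u,\delta_\varepsilon v)$$
is smooth up to $\varepsilon=0$, where it equals $u*v$. Note that $\mu_\varepsilon(x,u,0)=u$ and $\mu_\varepsilon(x,0,v)=v$. So on a small ball, independent of $(x,\varepsilon)$, the map $\mu_\varepsilon$ is a diffeomorphism onto its image in each of $u$ and $v$ separately.

Fix a closed ball $B\subset\mathfrak g$ about $0$. Choose it so small that, near $B$, these statements hold and $\Phi(x,\cdot)$ is a submersion. Lemma 3.1 imposes one more smallness condition. Fix $\chi\in C_c^\infty(\operatorname{int}B)$ with $\chi\ge0$ and $\chi=1$ near $0$.

### Operators

For a smooth family $k(x,\cdot,\varepsilon)$ of distributions on $\mathfrak g$, with $(x,\varepsilon)\in M\times[0,1]$, put
$$\operatorname{Op}_\varepsilon(k)f(x)=\big\langle k(x,u,\varepsilon),f(\Phi(x,\delta_\varepsilon u))\big\rangle,\qquad(\alpha_sk)(x,\cdot,\varepsilon)=(\delta_s)_*k(x,\cdot,s\varepsilon).$$
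Then $\operatorname{Op}_\varepsilon(\alpha_sk)=\operatorname{Op}_{s\varepsilon}(k)$. The generator of $\alpha_s$ is
$$\mathbf E=\varepsilon\partial_\varepsilon-\mathbf D,\qquad\mathbf Dk=\sum_iw_i\partial_{u_i}(u_ik).$$

A *kernel of order $m$* is such a family, supported in $B$, for which $a=(\mathbf E-m)k$ is a smooth function. We define $\Psi^m$ to consist of the operators $\operatorname{Op}_1(k)+R$, with $k$ of order $m$ and $R$ smoothing.

A family of affine order $m(z)$ is *holomorphic* if it has such a presentation with $k(z)$ holomorphic as a family of distributions, and with $a(z)$ and the Schwartz kernel of $R(z)$ holomorphic in $C^\infty$. The parameter ranges over a half-plane $\operatorname{Re}z>-c$ with $c>0$, or a product of two such half-planes.

Replacing $k$ by $\varepsilon k$ shows that $\Psi^{m-1}\subset\Psi^m$. The kernels $f(x)\delta(u)$ and $-\partial_i\delta(u)$ show that $C^\infty(M)\subset\Psi^0$ and $X_i\in\Psi^{w_i}$.

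Integrating the equation $(\mathbf E-m)k=a$ gives
$$k=s^{-m}\alpha_sk+\int_s^1t^{-m}\alpha_ta\,\frac{dt}t,\qquad0<s\le1.\tag{2.1}$$
This has three consequences.

First, replacing $k$ by $s^{-m}\alpha_sk$ shrinks the support as much as we wish, and changes the operator by a smoothing one. In particular, Schwartz kernels are smooth off the diagonal.

Second, take the Fourier transform of (2.1) in $u$, differentiate in $(x,\varepsilon)$, and then put $s=(1+|\xi|)^{-1}$. Every $(x,\varepsilon)$-derivative of $\hat k$ is $O((1+|\xi|)^{|\operatorname{Re}m|+1})$. So all these derivatives of $k$ lie in one Sobolev space.

Third, letting $s\to0$ gives
$$\operatorname{Op}_1(k)=\int_0^1\varepsilon^{-m}\operatorname{Op}_\varepsilon(a)\,\frac{d\varepsilon}\varepsilon\qquad(\operatorname{Re}m<0).\tag{2.2}$$

**Lemma 2.2.** *Elements of $\Psi^m$ and their transposes act continuously on $C^\infty(M)$. We have $\Psi^{m_1}\Psi^{m_2}\subset\Psi^{m_1+m_2}$, and products of holomorphic families are holomorphic.*

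*Proof.* Suppose that all $y$-derivatives of a compactly supported distribution $T(y,u)$ lie in one Sobolev space. This persists under a change of variables $(y,u)\mapsto(y',u)$, because $\partial_{y'}$ is a smooth combination of the $\partial_y$. The integral in $u$ is then a smooth function of $y'$.

Apply this observation to $g(x)k(x,u,1)$, with $g$ smooth and $y'=\Phi(x,u)$. It proves the claim about transposes. Hence smoothing operators form an ideal.

Given kernels $k_1,k_2$ with small supports, let $k_1\#k_2$ be the push-forward of
$$k_1(x,u,\varepsilon)\,k_2(\Phi(x,\delta_\varepsilon u),v,\varepsilon)$$
under $(u,v)\mapsto\mu_\varepsilon(x,u,v)$. By Lemma 2.1, $\operatorname{Op}_\varepsilon(k_1\#k_2)=\operatorname{Op}_\varepsilon(k_1)\operatorname{Op}_\varepsilon(k_2)$. Since $\delta_s\mu_{s\varepsilon}(x,u,v)=\mu_\varepsilon(x,\delta_su,\delta_sv)$, the maps $\alpha_s$ respect $\#$. Therefore
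$$(\mathbf E-m_1-m_2)(k_1\#k_2)=a_1\#k_2+k_1\#a_2.$$
Both terms are smooth by the observation. For the first, replace $u$ by $\mu_\varepsilon$ and integrate in $v$. For the second, replace $v$ by $\mu_\varepsilon$ and integrate in $u$. For holomorphic families all the bounds are locally uniform, which gives the last claim. ∎

### Amplitudes

An *amplitude* is a function $a\in C^\infty(M\times[0,1];\mathcal S(\mathfrak g))$ that vanishes unless $\delta_\varepsilon u\in B$.

**Lemma 2.3.** *Let $a$ be an amplitude.*

(a) *$\operatorname{Op}_\varepsilon(a)$ is uniformly bounded on each Sobolev space $H^k(M)$. For $\varepsilon>0$ its Schwartz kernel is smooth, with $C^k$ norm at most $\varepsilon^{-N_k}$ times a seminorm of $a(\cdot,\cdot,\varepsilon)$.*

(b) *$\operatorname{Op}_\varepsilon(a)^*=\operatorname{Op}_\varepsilon(a^*)$ for an amplitude $a^*$, which is compactly supported if $a$ is.*

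(c) *If $a,a'$ are compactly supported amplitudes, then for small $\varepsilon$ we have $\operatorname{Op}_\varepsilon(a)\operatorname{Op}_\varepsilon(a')=\operatorname{Op}_\varepsilon(a'')$, with $a''$ a compactly supported amplitude.*

(d) *$\operatorname{Op}_\varepsilon(a)\,\varepsilon^{2\nu}L=\operatorname{Op}_\varepsilon((\mathcal R+\varepsilon\mathcal R')a)$. Here*
$$\mathcal R=\sum_{j\le p}(-1)^{\nu/w_j}Y_j^{2\nu/w_j},$$
*and $\mathcal R'$ is a differential operator in $u$ whose coefficients are smooth in $(x,u,\varepsilon)$, with all derivatives of polynomial growth.*

(e) *The integral*
$$P_a(z)=\frac1{\Gamma(z)}\int_0^1\varepsilon^z\operatorname{Op}_\varepsilon(a)\,\frac{d\varepsilon}\varepsilon$$
*extends from $\operatorname{Re}z>0$ to an entire family of order $-z$.*

*Proof.* (a) The operator is an integral of weighted composition operators with the diffeomorphisms $\Phi(\cdot,v)$, $v\in B$. Its Schwartz kernel is the push-forward of $(\delta_\varepsilon)_*a$ under a submersion.

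(b) Take $a^*(x,u,\varepsilon)=\overline{a(\Phi(x,\delta_\varepsilon u),-u,\varepsilon)}$, multiplied by the Jacobian of $\Phi(\cdot,\delta_\varepsilon u)$ at $x$.

(c) Take $a''=a\#a'$. On compact sets and for small $\varepsilon$, the map $v\mapsto\mu_\varepsilon$ is $C^1$-close to a left translation, hence is a diffeomorphism onto its image.

(d) Differentiating Lemma 2.1 in $v_j$ at $v=0$ gives
$$\varepsilon^{w_j}(X_jf)(\Phi(x,\delta_\varepsilon u))=Y_j^\varepsilon\big[f(\Phi(x,\delta_\varepsilon u))\big],$$
where
$$Y_j^\varepsilon=Y_j+\varepsilon^{w_j}\delta_\varepsilon^{-1}(\partial_{v_j}b)(x,\delta_\varepsilon u,0)\cdot\partial_u.$$
Cut off $b$ outside a neighbourhood of $B$. By Taylor's formula, $Y_j^\varepsilon-Y_j$ is $\varepsilon$ times a vector field with coefficients of the stated type. Now integrate by parts, and use $X_j^*=-X_j-\operatorname{div}X_j$. Right multiplication by a function $g$ multiplies $a$ by $g(\Phi(x,\delta_\varepsilon u))$.

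(e) Put $k(z)=\Gamma(z)^{-1}\int_0^1s^z\alpha_sa\,ds/s$. For a test function $\varphi$, the pairing
$$\langle\alpha_sa,\varphi\rangle=\int a(x,u,s\varepsilon)\varphi(\delta_su)\,du$$
is smooth up to $s=0$. Hence $k(z)$ is entire. It is smooth for $u\ne0$ because $a$ is Schwartz, and $(\mathbf E+z)k(z)=a/\Gamma(z)$. So $\chi k(z)$ is a holomorphic kernel of order $-z$, and $\operatorname{Op}_1((1-\chi)k(z))$ is a holomorphic smoothing family. ∎

By (2.2), (b) and (e), $\Psi^{-m}$ is closed under adjoints for $m>0$.

## 3. The diagonal and its resolution

Let $\mathrm{Gr}$ be the Grassmannian of subspaces of codimension $n$ in $\mathfrak g$. For $\varepsilon>0$ put
$$K(x,\varepsilon)=\{u:X_{\delta_\varepsilon u}(x)=0\}\in\mathrm{Gr}.$$

**Lemma 3.1.** *For every Hörmander system there is a smooth function $J>0$ on $M\times B$ such that, for every amplitude $a$,*
$$\operatorname{Op}_\varepsilon(a)(x,x)=\frac{F_a(x,\varepsilon,K(x,\varepsilon))}{V(x,\varepsilon)},\qquad F_a(x,\varepsilon,K)=\int_Ka(x,u,\varepsilon)J(x,\delta_\varepsilon u)\,du.$$
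*The map $a\mapsto F_a\in C^\infty(M\times[0,1]\times\mathrm{Gr})$ is continuous.*

*Proof.* Work in a chart in which $dx$ is Lebesgue measure. A flow preserves its generator, so
$$\tfrac d{dt}\Phi(x,tv)=\partial_x\Phi(x,tv)\,X_v(x).$$
Integrating,
$$\Phi(x,v)-x=C(x,v)X_v(x),\qquad C(x,v)=\int_0^1\partial_x\Phi(x,tv)\,dt.$$
As $C(x,0)=1$, the matrix $C$ is invertible for $v\in B$ if $B$ is small. With $J=|\det C|^{-1}$, the diagonal value is
$$\int a\;\delta\big(\Phi(x,\delta_\varepsilon u)-x\big)\,du=\int a\,J(x,\delta_\varepsilon u)\;\delta\big(X_{\delta_\varepsilon u}(x)\big)\,du.$$
The map $A:u\mapsto X_{\delta_\varepsilon u}(x)$ is linear and onto. Thus $\delta(Au)$ is Euclidean measure on $\ker A$ divided by $\det(AA^t)^{1/2}$. This divisor equals $V$ by the Cauchy–Binet formula.

Patch the local functions $J$ with a partition of unity in $x$. The last assertion follows by parametrizing $K$ with a local orthonormal frame and differentiating under the integral. ∎

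In particular, for every Hörmander system,
$$|\operatorname{Tr}\operatorname{Op}_\varepsilon(a)|\le C(a)\,v(\varepsilon),\qquad\operatorname{Tr}\operatorname{Op}_\varepsilon(\chi)\asymp v(\varepsilon),\tag{3.1}$$
where $C(a)$ is a continuous seminorm.

For $F\in C^\infty(M\times[0,1]\times\mathrm{Gr})$ and $\operatorname{Re}z>nr$, put
$$I_F(\varepsilon)=\int_M\frac{F(x,\varepsilon,K(x,\varepsilon))}{V(x,\varepsilon)}\,dx,\qquad Z(z;F)=\int_0^1\varepsilon^zI_F(\varepsilon)\,\frac{d\varepsilon}\varepsilon.$$

We use Hironaka's principalization theorem ([Hi]; [BM, Theorem 1.10]) in the following form. Given a nonzero finitely generated ideal of real-analytic functions, there is locally a proper analytic map from a manifold, which is an isomorphism off the zero set of the ideal. In suitable local coordinates, the pulled-back ideal is generated by a monomial and the Jacobian is a unit times a monomial. For a polynomial ideal the map exists globally, and the preimage of the zero set is a divisor with simple normal crossings. If the ideal is a product, each factor also becomes monomial.

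**Proposition 3.2.** *Suppose the system is tame. Then $Z(z;\cdot)$ extends to a meromorphic family of continuous linear functionals on $\mathbb C$. For some $q$, its poles lie in $q^{-1}\mathbb Z$ and have order at most $n+1$. Moreover,*
$$I_F(\varepsilon)\sim\sum_{j\ge j_0}\sum_{k=0}^nc_{jk}(F)\,\varepsilon^{j/q}|\log\varepsilon|^k.\tag{3.2}$$
*If $F$ is supported over an open set on which the system is equiregular, the poles are simple and lie in $\mathbb Z$.*

*Proof.* We may insert a cutoff $\eta(\varepsilon)$, equal to $1$ near $0$ and of arbitrarily small support, since the rest of the integral is entire. By partitions of unity and the properness of $\pi$, we may work in one chart of $W$.

Let $g_{jl}$ be analytic generators of $\pi^*\mathcal I_j$, and let $g$ be the analytic factor of $\det d\pi$. Consider the analytic ideal
$$\mathcal J=(\varepsilon^jg_{jl}:j\le nr).$$
We may take $1$ as the generator of $\pi^*\mathcal I_{nr}$, so $\varepsilon^{nr}\in\mathcal J$. Over $C^\infty$, the ideal $\mathcal J$ generates the same ideal as the functions $\varepsilon^{w(I)}\lambda_I\circ\pi$.

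Principalize $\varepsilon g\mathcal J$. Near a point over $\varepsilon=0$ there are coordinates $y\in\mathbb R^{n+1}$ in which
$$\varepsilon=\pm y^A,\qquad\mathcal J=(y^\beta),\qquad dx\,d\varepsilon=|y^\gamma|\,e(y)\,dy,$$
with $e$ smooth and positive. Here $A\ne0$, and we have absorbed the unit in $\varepsilon$ into one coordinate. Since $\varepsilon^{nr}\in\mathcal J$, we have $\beta_i=0$ whenever $A_i=0$.

Equality of the two smooth ideals gives
$$\varepsilon^{w(I)}\lambda_I=y^\beta f_I(y),$$
where the $f_I$ are smooth and have no common zero. Hence $V/|y^\beta|$ is smooth and positive. The Plücker coordinates of $K(x,\varepsilon)^\perp$ are $[\varepsilon^{w(I)}\lambda_I]=[f_I]$. So $K$ extends to a smooth function of $y$.

The set $\{\varepsilon>0\}$ is, up to a null set, a union of orthants. Our integral is therefore a finite sum of terms
$$\int_{\mathbb R_+^{n+1}}y^{(z-1)A-\beta+\gamma}\,G_F(y)\,dy.$$
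Here $G_F$ is smooth up to the boundary, has compact support, and depends continuously and linearly on $F$.

Variables with $A_i=0$ have nonnegative exponents. Integrate repeatedly by parts in the other variables. This gives the continuation, and each variable contributes at most simple poles, located in $A_i^{-1}\mathbb Z$. It also gives rapid decay as $|\operatorname{Im}z|\to\infty$ in vertical strips. Mellin inversion and a shift of contour yield (3.2).

On an equiregular set, let $Q=\sum_jj\dim(\mathcal F^j(x)/\mathcal F^{j-1}(x))$. There $\mathcal I_j=0$ for $j<Q$, and $\mathcal I_Q=(1)$. So $V/\varepsilon^Q$ is already smooth and positive, $K$ is smooth up to $\varepsilon=0$, and $\varepsilon^QI_F$ is smooth. This proves the last claim. ∎

Taking $F=1$ and using $v\gtrsim\varepsilon^{-n}$ proves (1.1).

**Proof of Theorem 1.** In the first two cases take $\pi=\mathrm{id}$.

For the third, cover $M$ by finitely many charts $U$. Up to a common unit, $\lambda_I=P_I\circ j^rX$, where $P_I$ is a universal polynomial on the space $\mathsf J$ of $r$-jets of $p$-tuples of vector fields on $U$. Let $\varpi:\mathsf J'\to\mathsf J$ principalize the product of the nonzero $P_I$, and let $D$ be the resulting divisor. Let $D_S$ range over the intersections of components of $D$, including $D_\varnothing=\mathsf J'$.

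For a residual set of $X$, the map $j^rX$ is transverse to every map $\varpi|_{D_S}$. This follows from the usual proof of Thom's theorem. Transversality over a compact subset of $U\times D_S$ is an open condition. To see that it is dense, add to $X$ arbitrary polynomials of degree at most $r$, cut off away from that compact set. The resulting family of jet maps is a submersion, so its fibre product with $D_S$ is a manifold. Apply Sard's theorem to the projection of this manifold to the space of polynomials.

For such an $X$, put $W=\varpi^{-1}(j^rX(U))$. It is an $n$-manifold, and the induced map $\pi:W\to U$ is proper. The differential $d\varpi$ identifies the normal bundle of $W$ with that of $j^rX(U)$. It follows that $W$ is transverse to every $D_S$, and that $\det d\pi$ is a unit times $\det d\varpi|_W$.

By transversality, local equations of the components of $D$ restrict to part of a smooth coordinate system on $W$. In these coordinates, $\det d\pi$ and each nonzero $\lambda_I\circ\pi$ are units times monomials. Finally, $\pi$ is a diffeomorphism from $W\setminus D$ onto $U\setminus\pi(W\cap D)$, and both removed sets are closed and null. ∎

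## 4. Complex powers

Tameness is not needed in this section.

**Proposition 4.1.** *There is an amplitude $h$ such that*
$$e^{-\varepsilon^{2\nu}L}=\operatorname{Op}_\varepsilon(h)+O(\varepsilon^\infty)\quad\text{in }C^\infty(M\times M).$$
*The powers $\Lambda^{-z}$ form a holomorphic family of order $-z$ on $\operatorname{Re}z>-1$.*

*Proof.* The operator $\mathcal R$ is a positive Rockland operator. Its heat kernel satisfies $p_t=(\delta_{t^{1/2\nu}})_*p_1$, with $p_1\in\mathcal S(\mathfrak g)$ and $\int p_1=1$ [FR, §4.1 and Theorem 4.2.7].

We first solve
$$\big(\mathbf E+2\nu(\mathcal R+\varepsilon\mathcal R')\big)h=0$$
in formal series $\sum\varepsilon^jh_j$, starting with $h_0=p_1$. For $j\ge1$ the equation reads $(j-\mathbf D+2\nu\mathcal R)h_j=g_j$, where $g_j\in C^\infty(M;\mathcal S(\mathfrak g))$ is determined by the earlier terms. Using group convolution, put
$$U(t)=\frac1{2\nu}\int_0^ts^{j/2\nu}\big((\delta_{s^{1/2\nu}})_*g_j\big)*p_{t-s}\,\frac{ds}s.$$
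The integral converges in $C^\infty(M;\mathcal S)$. Indeed, on each half of the interval, one factor is bounded in $\mathcal S$ and the other has bounded absolute moments of all orders.

We have $U(t)=t^{j/2\nu}(\delta_{t^{1/2\nu}})_*U(1)$, and $(\partial_t+\mathcal R)U=g_j/2\nu$ at $t=1$. So $h_j=U(1)$ solves the equation.

Sum the series by Borel's lemma and multiply by $\chi(\delta_\varepsilon u)$, which does not change the Taylor series. This gives an amplitude $h$. Put $H(t)=\operatorname{Op}_{t^{1/2\nu}}(h)$. By Lemma 2.3(a) and (d), the operator $R(t)=H'(t)+H(t)L$ has Schwartz kernel $O(t^\infty)$ in $C^\infty$. Also $H(t)\to1$ strongly on $L^2$. Duhamel's formula gives
$$S(t):=H(t)-e^{-tL}=\int_0^tR(s)e^{-(t-s)L}\,ds.$$
Thus $S(t):L^2\to H^k$ is $O(t^\infty)$ for every $k\ge0$. It follows that $e^{-tL}=H(t)^*-S(t)^*$ is uniformly bounded on $H^{-k}$. Using the formula again, $S(t):H^{-k}\to H^k$ is $O(t^\infty)$. This proves the first claim.

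Mellin's formula now gives
$$\Lambda^{-z}=\frac{2\nu\,\Gamma(z)}{\Gamma(z/2\nu)}\,P_h(z)+\text{an entire smoothing family}.$$
The scalar factor is holomorphic on $\operatorname{Re}z>-1$. Apply Lemma 2.3(e). ∎

In particular, $\Lambda$ has discrete spectrum and smooth eigenfunctions. By (3.1), $\operatorname{Tr}e^{-\varepsilon^{2\nu}L}\lesssim v(\varepsilon)$. Together with Lemma 2.3(d), this gives
$$\operatorname{rank}1_{\{\Lambda\le1/\varepsilon\}}\lesssim v(\varepsilon),\qquad\|\operatorname{Op}_\varepsilon(a)\Lambda^k\|\lesssim\varepsilon^{-k}\quad(k\in2\nu\mathbb N).\tag{4.1}$$
Conversely, for large $k$,
$$v(\varepsilon)\lesssim\operatorname{Tr}\operatorname{Op}_\varepsilon(\chi)\lesssim\operatorname{Tr}(1+\varepsilon^k\Lambda^k)^{-1}.$$
Take Mellin transforms of this bound and of the heat trace bound. Locally uniformly for real $s>0$, we obtain
$$\operatorname{Tr}\Lambda^{-s}\asymp\int_0^1\varepsilon^sv(\varepsilon)\,\frac{d\varepsilon}\varepsilon,\tag{4.2}$$
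where both sides may be infinite.

## 5. Proof of Theorem 2

Let $P(z)$ be a holomorphic family in one or two variables. When $\operatorname{Re}m(z)$ is sufficiently negative, the integral (2.2) converges in a high $C^k$ norm of Schwartz kernels. Lemma 3.1 then gives
$$\operatorname{Tr}P(z)=Z(-m(z);F_{a(z)})+\operatorname{Tr}R(z).\tag{5.1}$$
By Proposition 3.2, the right side is meromorphic. Its poles have order at most $n+1$ and lie along $m(z)\in q^{-1}\mathbb Z$. We keep the notation $\operatorname{Tr}$ for this continuation.

**Part (1).** Apply (5.1) to $P\Lambda^{-z}$. To reach all of $\mathbb C$, use $\zeta_P(z)=\zeta_{PL^j}(z+2\nu j)$.

**Part (2).** Let $k\le n+1$ be the largest order of a pole of $\operatorname{Tr}P(z)$ at $0$, taken over all holomorphic families of order $m-z$. Fix one such family and consider
$$G(z,w)=(z+w)^k\operatorname{Tr}\big(P(z)\Lambda^{-w}\big).$$
By Lemma 2.2 and (5.1), $(z+w)^{n+1-k}G$ is holomorphic near $(0,0)$.

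For each small fixed $w$, the family $s\mapsto P(s-w)\Lambda^{-w}$ has order $m-s$. Its trace therefore has a pole of order at most $k$ at $s=0$. So $(z+w)^{n+1-k}G$ vanishes to order $n+1-k$ along $z+w=0$, and $G$ itself is holomorphic near $(0,0)$. Restricting to the two axes gives
$$\lim_{z\to0}z^k\operatorname{Tr}P(z)=G(0,0)=\lim_{w\to0}w^k\zeta_{P(0)}(w).$$
The left side is nonzero for some family. Hence $k=\kappa(m)$, and the assertion about families follows.

Now let the orders of $A$ and $B$ sum to $m$. For large $\operatorname{Re}z$,
$$\operatorname{Tr}(A\Lambda^{-z}B)=\operatorname{Tr}(BA\Lambda^{-z}).$$
Indeed, this holds with any smoothing operator in place of $\Lambda^{-z}$, and both sides are continuous in a sufficiently high $C^k$ norm of its kernel. Both families have order $m-z$, and their values at $0$ are $AB$ and $BA$. Hence $\operatorname{Res}_m(AB)=\operatorname{Res}_m(BA)$.

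**Part (3).** On $\mathbb Z$ the function $\kappa(m)$ is nondecreasing and bounded, so it is eventually constant. By part (2), $\operatorname{Res}$ is a nonzero trace.

It remains to show that $\kappa\ge1$. Let $Q_0$ be the least $w(I)$ with $\lambda_I\not\equiv0$. Choose $f\ge0$, $f\not\equiv0$, supported where one such $\lambda_I$ does not vanish. On its support $V\asymp\varepsilon^{Q_0}$. By Lemma 3.1, $\operatorname{Tr}P_{f\chi}(Q_0+z)\asymp1/z$ as $z\downarrow0$. Thus $\kappa\ge\kappa(-Q_0)\ge1$. A constant smoothing family has no pole, so $\operatorname{Res}$ vanishes on smoothing operators. ∎

## 6. Proof of Theorem 3

Write $v_0(\varepsilon)=\varepsilon^{-d}|\log\varepsilon|^\ell$. For every amplitude $a$, the function $\operatorname{Tr}\operatorname{Op}_\varepsilon(a)$ has an expansion (3.2), and it is $O(v_0)$ by (3.1). Hence the limit
$$\tau(a)=\lim_{\varepsilon\to0}\operatorname{Tr}\operatorname{Op}_\varepsilon(a)/v_0(\varepsilon)\tag{6.1}$$
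exists.

**Part (1).** We combine the method of moments with the perturbation argument of Birman and Solomyak [BS]. By (2.2),
$$T=\int_0^1\eta^m\operatorname{Op}_\eta(a)\,\frac{d\eta}\eta+R.\tag{6.2}$$
Averaging with the adjoint, we may assume that $\operatorname{Op}_\eta(a)$ and $R$ are self-adjoint. Fix $\rho>1$. For small $\varepsilon$ put
$$S_\varepsilon=\varepsilon^{-m}\int_{\varepsilon/\rho}^{\rho\varepsilon}\eta^m\operatorname{Op}_\eta(a)\,\frac{d\eta}\eta=\operatorname{Op}_\varepsilon\Big(\int_{1/\rho}^\rho s^m\alpha_sa\,\frac{ds}s\Big).$$
These operators are self-adjoint and uniformly bounded. By Lemma 2.3(c) and (6.1), $\operatorname{Tr}(S_\varepsilon^j)/v_0(\varepsilon)$ converges for every $j\ge1$.

Consider the positive measures that give mass $\lambda^2/v_0(\varepsilon)$ to each eigenvalue $\lambda$ of $S_\varepsilon$. They are supported in a fixed compact interval and their moments converge, so they converge weakly. Therefore
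$$g_\rho(t)=\lim_{\varepsilon\to0}n_+(t;S_\varepsilon)/v_0(\varepsilon)$$
exists and is finite for all but countably many $t>0$.

Next we estimate $\varepsilon^{-m}T-S_\varepsilon$. The part of the integral with $\eta<\varepsilon/\rho$ has norm at most $C\rho^{-m}$. For the remaining part, let
$$E=1_{\{\Lambda\le1/(\sqrt\rho\,\varepsilon)\}}.$$
By (4.1), $\operatorname{rank}E\le C\rho^{-d/2}v_0(\varepsilon)$ for small $\varepsilon$. For $k>2m$ in $2\nu\mathbb N$, (4.1) also gives
$$\Big\|\varepsilon^{-m}\Big(\int_{\rho\varepsilon}^1\eta^m\operatorname{Op}_\eta(a)\,\frac{d\eta}\eta+R\Big)(1-E)\Big\|\le C\varepsilon^{-m}(\rho\varepsilon)^{m-k}(\sqrt\rho\,\varepsilon)^k=C\rho^{m-k/2}.$$
The constants do not depend on $\rho$. So, for small $\varepsilon$, the difference $\varepsilon^{-m}T-S_\varepsilon$ is the sum of an operator of norm at most $\theta$ and an operator of rank at most $\theta v_0(\varepsilon)$. Here $\theta=\theta(\rho)\to0$ as $\rho\to\infty$.

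Let $\overline c$ and $\underline c$ be the upper and lower limits of $n_+(\varepsilon^m;T)/v_0(\varepsilon)$. Replacing $\varepsilon^m$ by $t\varepsilon^m$ multiplies both by $t^{-d/m}$. Choose $t\in[1,2]$ at which $g_\rho(t)$ exists. For $\theta<1$, the min–max principle gives
$$(t+\theta)^{-d/m}\,\overline c-\theta\le g_\rho(t)\le(t-\theta)^{-d/m}\,\underline c+\theta.$$
Thus $\overline c<\infty$, and letting $\rho\to\infty$ gives $\overline c=\underline c$. The same argument applies to $-T$.

If $c_+(\Lambda^{-1})$ were zero, we would have $\operatorname{Tr}\Lambda^{-d-z}=o(z^{-\ell-1})$ as $z\downarrow0$. This contradicts (4.2).

**Part (2).** For a family of order $-d-z$, formulas (3.1), (5.1) and (6.1) give
$$\lim_{z\downarrow0}z^{\ell+1}\operatorname{Tr}P(z)=\ell!\,\tau(a(0)).$$
By (4.2), the limit is nonzero for $\Lambda^{-d-z}$. Hence $\kappa(-d)=\ell+1$.

Let $T\in\Psi^{-d}$ be self-adjoint. The family $T\Lambda^{-z}$ provides a presentation (6.2), with $m=d$, for which $\operatorname{Res}_{-d}T=\ell!\,\tau(a)$. Let $T_\varepsilon$ be obtained from (6.2) by integrating over $[\varepsilon,1]$ only. Then
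$$\|T-T_\varepsilon\|\lesssim\varepsilon^d,\qquad\|T_\varepsilon\Lambda^k\|\lesssim\varepsilon^{d-k}\quad(k>d,\ k\in2\nu\mathbb N).$$
Put $E_1=1_{\{|T|>\varepsilon^d\}}$ and $E_2=1_{\{\Lambda\le1/\varepsilon\}}$. Let $E$ be the orthogonal projection onto the sum of their ranges. By part (1) and (4.1), it has rank $O(v_0(\varepsilon))$. Each of the operators
$$T(E-E_1),\qquad(T-T_\varepsilon)E,\qquad T_\varepsilon(1-E)$$
has trace norm $O(\varepsilon^dv_0(\varepsilon))$. For the first two, multiply the norm by the rank. For the third, use $\operatorname{Tr}(\Lambda^{-k}(1-E_2))\lesssim\varepsilon^kv_0(\varepsilon)$, which follows from (4.1).

Thus $\operatorname{Tr}(TE_1)=\operatorname{Tr}T_\varepsilon+O(|\log\varepsilon|^\ell)$. Integrating the expansion (3.2), we get
$$\sum_{|\lambda_j(T)|>\varepsilon^d}\lambda_j(T)=\frac{\operatorname{Res}_{-d}T}{(\ell+1)!}\,|\log\varepsilon|^{\ell+1}+O(|\log\varepsilon|^\ell).$$
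By part (1) and partial summation, the left side is also
$$\Big(\frac{d\,(c_+-c_-)}{\ell+1}+o(1)\Big)|\log\varepsilon|^{\ell+1}.$$
This proves the formula for $c_+-c_-$.

Inverting the asymptotics of part (1), the eigenvalues of the positive and negative parts of $T$ satisfy
$$\lambda_j(T_\pm)=(c_\pm d^{-\ell}+o(1))\,j^{-1}\log^\ell j.$$
Hence $\operatorname{Tr}_\omega T=(c_+-c_-)/((\ell+1)d^\ell)$, which is the stated formula. For general $T$, take real and imaginary parts. ∎

## 7. Proof of Theorem 4

### The equiregular calculus

Let the system be equiregular, with homogeneous dimension $Q$. Locally choose $I$ with $w(I)=Q$ and $\lambda_I\ne0$, and put $\mathfrak g'=\operatorname{span}\{e_i:i\in I\}$. In exponential coordinates, the calculus $\Psi_H$ of [vEY] is defined as in §2, with $\mathfrak g'$ in place of $\mathfrak g$. We check that $\Psi=\Psi_H$.

Define $\vartheta(x,u)\in\mathfrak g'$ by $\Phi(x,\vartheta(x,u))=\Phi(x,u)$. Exponential coordinates of an adapted frame are privileged [CP], so $\vartheta_i(x,\delta_\varepsilon u)=O(\varepsilon^{w_i})$. Hence $\delta_\varepsilon^{-1}\vartheta(x,\delta_\varepsilon u)$ is smooth up to $\varepsilon=0$. It is the identity on $\mathfrak g'$, so it is a submersion near $0$.

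Push-forward along this map commutes with $\alpha_s$, which gives $\Psi^m\subset\Psi_H^m$. Every smooth function of small support on $\mathfrak g'$ is the push-forward of a smooth function, so (2.2) gives equality for $\operatorname{Re}m<0$. For general $m$, write $P=(PL^{-j})L^j$.

We use two standard facts about $\Psi_H$ [vEY, DH, CY]. First, its operators are locally, modulo smoothing operators, those of the form
$$Pf(x)=(2\pi)^{-n}\iint e^{iu\cdot\xi}\,p(x,\xi)f(\Phi(x,u))\,d\xi\,du,\qquad u\in\mathfrak g'.$$
Here the kernel is cut off to small $u$, and $p\sim\sum_{j\le m}p_j$ with $p_j$ homogeneous of degree $j$ for the dilations. Second, $\operatorname{Res}(fP)=\int_Mf\,c_P$, where $c_P$ is the smooth density
$$c_P=(2\pi)^{-n}\Big(\int_{\|\xi\|=1}p_{-Q}\,\iota_{\mathcal E}d\xi\Big)\frac{dx}{|\lambda_I|}.$$
In this formula $\mathcal E=\sum w_i\xi_i\partial_{\xi_i}$, and $\|\cdot\|$ is a smooth homogeneous norm.

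### Uniqueness

We adapt the commutator argument of [Po]. Fix an embedding $(f_1,\dots,f_{2n}):M\to\mathbb R^{2n}$, and put
$$\mathcal C=\Big\{\sum_{j=1}^{2n}[f_j,A_j]:A_j\in\Psi^{\mathbb Z}\Big\}.$$
Multiplying a Schwartz kernel by $g\in C^\infty(M\times M)$ preserves $\Psi^m$: multiply $k$ by $g(x,\Phi(x,\delta_\varepsilon u))$. The functions $f_j(x)-f_j(y)$ generate the ideal of the diagonal. So if $g$ vanishes on the diagonal, the resulting operator lies in $\mathcal C$.

*Claim: if $c_P=0$, then $P\in\mathcal C$.*

By the preceding remark and a partition of unity, we may assume that the kernel of $P$ is supported near one point of the diagonal. Then $P$ is given exactly by a symbol $p$. It suffices to write $p=\sum\partial_{\xi_i}q_i$ with classical symbols $q_i$ of integer order, because $\partial_{\xi_i}$ multiplies the kernel by $-iu_i$, which vanishes on the diagonal.

For $j\ne-Q$, Euler's identity gives
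$$(j+Q)\,p_j=\sum_i\partial_{\xi_i}(w_i\xi_ip_j).$$
For $j=-Q$, the form $p_{-Q}\,\iota_{\mathcal E}d\xi$ has integral zero on the sphere, which is connected since $n\ge2$. So it equals $d\beta$, with $\beta$ dilation-invariant and depending smoothly on $x$. Then
$$p_{-Q}\,d\xi=-d\big(d\log\|\xi\|\wedge\beta\big),$$
which expresses $p_{-Q}$ as the divergence of homogeneous functions of degrees $w_i-Q$.

After asymptotic summation, a Schwartz symbol remains. Let $\psi$ be a cutoff equal to $1$ near $\xi=0$. The divergence of $(1-\psi)\|\xi\|^{-Q}\mathcal E$ is compactly supported and has nonzero integral. Subtracting an $x$-dependent multiple of it, we may assume that the remainder has integral zero in $\xi$. It is then the divergence of Schwartz functions. This proves the claim.

Choose $P_0\in\Psi^{-Q}$ with $c_{P_0}=dx$. For a vector field $Y$, the trace property gives
$$\operatorname{Res}(f[Y,P_0])=-\operatorname{Res}((Yf)P_0),\qquad\text{so}\qquad c_{[Y,P_0]}=(\operatorname{div}Y)\,dx.$$
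Suppose $\operatorname{Res}P=0$. Since $M$ is connected, $c_P=(\operatorname{div}Y)\,dx$ for some complex vector field $Y$. By the claim, $P-[Y,P_0]\in\mathcal C$. So $P$ is a sum of $2n+1$ commutators.

### Failure of uniqueness

On $\mathbb T^2$ take $X_1=\partial_x$ and $X_2=\sin(kx)\,\partial_y$, both of weight $1$. Then $V\asymp\varepsilon^2(|\sin kx|+\varepsilon)$, so $(d,\ell)=(2,1)$ and $\kappa\ge2$. By the last statement of Proposition 3.2, $\operatorname{Res}(gP)=0$ whenever $g$ vanishes near the $2k$ circles $\{\sin kx=0\}$.

Let $\varphi_i$ equal $1$ near the $i$-th circle and $0$ near the others, and put $\tau_i(P)=\operatorname{Res}(\varphi_iP)$. Choose $g$ equal to $1$ near $\operatorname{supp}d\varphi_i$ and to $0$ near the circles. The kernel of $(1-g)[\varphi_i,A]$ vanishes near the diagonal, so this operator is smoothing. Hence
$$\tau_i([A,B])=\operatorname{Res}([\varphi_i,A]B)=\operatorname{Res}(g[\varphi_i,A]B)=0.$$
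Thus each $\tau_i$ is a trace.

Their sum is $\operatorname{Res}\ne0$. Translation by $\pi/k$ in $x$ preserves $L$ and the calculus, and permutes the $\tau_i$ cyclically. So none of them is zero. They are linearly independent because $\tau_i(\varphi_jP)=\delta_{ij}\tau_i(P)$. ∎

## 8. Sharpness

**Poles of order $n+1$ occur.** On $\mathbb T^n$, give the fields $\sin x_i\,\partial_i$ weight $1$ and the fields $\partial_i$ weight $2$. This system is analytic, and
$$V=\varepsilon^n\prod_i(\sin^2x_i+\varepsilon^2)^{1/2}.$$
So $(d,\ell)=(n,n)$, and $\kappa(-n)=n+1$ by Theorem 3.

**Theorem 2(1) fails for some smooth systems.** Flat coefficients are known to produce exotic Weyl laws [CHT]. For an explicit example, take the fields $\partial_x$, $\sin x\,\partial_y$ and $e^{-1/\sin^2y}\,\partial_y$ on $\mathbb T^2$, all of weight $1$. Then $V\asymp\varepsilon^2(|\sin x|+e^{-1/\sin^2y}+\varepsilon)$. As $\varepsilon\to0$,
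$$v(\varepsilon)\asymp\varepsilon^{-2}\int\min\big(\sin^{-2}y,\,|\log\varepsilon|\big)\,dy\asymp\varepsilon^{-2}|\log\varepsilon|^{1/2}.$$
By (4.2), $\operatorname{Tr}\Lambda^{-2-z}\asymp z^{-3/2}$ as $z\downarrow0$. No meromorphic function behaves in this way.
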